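\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{Cor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{The word problem for Adian semigroups and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A single algorithm solves the word problem for all semigroups and groups given by finite Adian (cycle-free) presentations. This confirms a conjecture of Adian.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite alphabet and let $R$ be a finite set of pairs $(u,v)$ with $u,v\in X^+$. The positive presentation $P=(X,R)$ defines a semigroup $Sgp\langle X\vert R\rangle$, an inverse semigroup $Inv\langle X\vert R\rangle$ and a group $Gp\langle X\vert R\rangle$. It also defines two graphs on the vertex set $X$. Each $(u,v)\in R$ contributes to the {\it left graph} $LG(P)$ an edge between the first letters of $u$ and $v$, and to the {\it right graph} $RG(P)$ an edge between their last letters. We call $P$ {\it cycle-free}, or an {\it Adian presentation}, when both graphs are forests; loops and multiple edges count as cycles. Adian \cite{AD} proved that $Sgp\langle X\vert R\rangle$ then embeds in $Gp\langle X\vert R\rangle$, and Remmers \cite{RM} gave a geometric proof.

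Adian conjectured in 1976 that these semigroups have decidable word problem (see \cite[Section 2]{IN}). For one relation this follows from the theorem of Magnus \cite{MG}. Sarkisyan \cite{S1} reduced the word problem of an Adian group to the word and divisibility problems of the semigroup, and in \cite{S2} she claimed a solution of all these problems. Oganesyan later found a gap in that proof. A solution is also claimed in the preprint \cite{ML}, but the subsequent survey \cite[Section 4.4]{NB} records even the word problem of the semigroups as open. We use nothing from \cite{S2} or \cite{ML}.

Inam, Meakin and Ruyle \cite{IMR} showed that $Inv\langle X\vert R\rangle$ is {\it $E$-unitary} when $P$ is an Adian presentation: a word is an idempotent of the inverse semigroup exactly when it is trivial in the group. Using this, Inam \cite{IN} solved the word problem under the hypothesis that every positive word has a finite Sch\"utzenberger complex. That hypothesis already fails for the relation $a=bab$.

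A group is {\it locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\ZZ$. For a countable group $G$, let $\mathcal U(G)$ be the algebra of operators affiliated to the group von Neumann algebra $\mathcal N(G)$. It is the classical ring of fractions of $\mathcal N(G)$ \cite[Chapter 8]{LU}. We need the following theorem of Jaikin-Zapirain and L\'opez-\'Alvarez (\cite[Theorem 1.1 and Corollary 1.4]{JL}; see also \cite[Section 2.3]{JLi}).

\begin{Prop}\label{hughes}
Let $G$ be a countable locally indicable group.
\begin{enumerate}
\item[(i)] The division closure $D$ of $\QQ G$ in $\mathcal U(G)$ is a division ring.
\item[(ii)] For $H\le G$ let $D_H$ be the division subring of $D$ generated by $H$. If $H$ is finitely generated, $N\trianglelefteq H$, and $H/N$ is infinite cyclic with generator $hN$, then the powers of $h$ are left linearly independent over $D_N$.
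\end{enumerate}
\end{Prop}

Our result is that the word problem is decidable in $Gp\langle X\vert R\rangle$ and in $Sgp\langle X\vert R\rangle$ for every finite Adian presentation, uniformly in the presentation. The proof avoids the divisibility problems. It settles neither those problems nor the full word problem of $Inv\langle X\vert R\rangle$.

As in Magnus's method and Howie's towers \cite{HO}, we lift a proof of an equality $w=1$ through a sequence of infinite cyclic covers. With several relations the complexes in this sequence grow, so one needs a new reason for the process to stop. We show that the Fox matrix of $P$ has a right inverse over $D$, and we carry a rational formula for this inverse through the covers. The formula bounds the part of each cover that is needed, and its complexity decreases. The result is a computable bound on the size of a certificate for $w=1$. The idea of induction on the complexity of rational expressions is due to Hughes \cite{HU} and to Dicks, Herbera and S\'anchez \cite{DHS}, who used it to prove a uniqueness theorem for division rings.

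\section{Main Theorem}

We begin with the complexes that take the place of planar diagrams. Two paths are {\it parallel} if they have the same initial vertex and the same terminal vertex. A {\it directed complex} is a 2-complex with oriented edges in which each 2-cell is attached along $pq^{-1}$, where $p$ and $q$ are nonempty parallel directed paths, called its {\it sides}. Maps send edges to edges and 2-cells to 2-cells, and respect orientations and sides. We write $o(\cdot)$ for the initial vertex of an edge or a 2-cell, $|Z|$ for the number of cells of $Z$ of all dimensions, and $b_1(Z)$ for $\dim H_1(Z;\QQ)$. A {\it source} is a vertex with no incoming edge, a {\it sink} is a vertex with no outgoing edge, and a {\it directed cycle} is a nonempty closed directed path.

The {\it left link} of a vertex $v$ is the graph whose vertices are the edges leaving $v$, and in which each 2-cell $\sigma$ with $o(\sigma)=v$ joins the first edges of its two sides. The {\it right link} is dual. An {\it Adian complex} is a directed complex in which all left and right links are forests. Counting each edge and 2-cell of a finite Adian complex $Z$ at its initial vertex gives
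\begin{equation}\label{euler}
\chi(Z)=\sum_v\bigl(1-\text{number of components of the left link of }v\bigr).
\end{equation}
The same formula holds with right links.

A map is {\it folded} if no two edges, and no two 2-cells, with the same image share their initial vertex or their terminal vertex. A folded map embeds links, so its domain is an Adian complex whenever its target is. Any map from a finite connected complex can be folded by identifying offending pairs of edges and then duplicate 2-cells. These identifications are surjective on fundamental groups.

The first two lemmas are essentially known \cite{RM,GE,WI}.

\begin{lemma}\label{collapse}
Let $Z$ be a finite connected Adian complex.
\begin{enumerate}
\item[(i)] If $Z$ has no directed cycle, then it is homotopy equivalent to a graph.
\item[(ii)] If $b_1(Z)=0$, then $Z$ is contractible and has no directed cycle. Moreover, deleting a source or a sink, with all open cells incident to it, leaves a complex with contractible components.
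\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a source and let $Z^-$ be the result of deleting it. Then $Z$ is obtained from $Z^-$ by attaching a cone on the left link of $v$, which is a forest. Up to homotopy, $Z$ therefore consists of $Z^-$, the point $v$, and one arc from $v$ to $Z^-$ for each component of the link. In case (i) a source exists, and the claim follows by induction on $|Z|$.

In case (ii) we have $\chi(Z)\ge1$, so the dual of \eqref{euler} provides a source $v$. Since $b_1(Z)=0$, the arcs end in different components of $Z^-$, and each component has $b_1=0$. No directed cycle passes through $v$. Induction and duality finish the proof.
\end{proof}

\begin{lemma}\label{indicable}
If $A$ is a connected Adian complex, then $\pi_1(A)$ is locally indicable and no directed cycle of $A$ is null-homotopic.
\end{lemma}

\begin{proof}
Folding a van Kampen diagram for a directed cycle would contradict Lemma \ref{collapse}(ii).

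Let $H\le\pi_1(A)$ be finitely generated with finite abelianization. Finitely many relations among its generators already make the abelianization finite. Take the one-point union of loops for the generators and of van Kampen diagrams for these relations, and fold it to obtain $Z\to A$. The loops generate $\pi_1(Z)$. They satisfy the chosen relations, because a path in $Z$ is determined by its initial vertex and its image. Hence $b_1(Z)=0$, so $Z$ is contractible and $H$ is trivial.
\end{proof}

From now on $P=(X,R)$ is a finite Adian presentation, $G=Gp\langle X\vert R\rangle$, and $\ell$ is the largest length of $uv$ for $(u,v)\in R$. Let $\cK$ be the presentation complex. Its links are $LG(P)$ and $RG(P)$, so it is an Adian complex. Thus $G$ is locally indicable and Proposition \ref{hughes} provides a division ring $D\supseteq\QQ G$. A {\it complex over $P$} is a directed complex with a map to $\cK$. Its edges are labeled by letters, and maps between such complexes are required to commute with the maps to $\cK$.

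Let $\cC$ be the universal cover of $\cK$, with vertex set $G$. By the two lemmas, $\cC$ has no directed cycle and $H_2(\cC)=0$. Every integral 1-cycle of $\cC$ is therefore the boundary of a unique 2-chain, its {\it filling}.

\begin{theorem}\label{main}
There is an algorithm which, given a finite Adian presentation $(X,R)$ and a word $w\in(X\cup X^{-1})^*$, decides whether $w=1$ in $Gp\langle X\vert R\rangle$. Consequently the word problem of $Sgp\langle X\vert R\rangle$ is also decidable, uniformly in the presentation.
\end{theorem}

The proof has three parts. Lemmas \ref{lens} and \ref{layers} show that a trivial word can be filled in a bounded number of rounds, each of which is detected by homology. Lemmas \ref{order} and \ref{fox} invert the Fox matrix. Lemmas \ref{fractions}--\ref{bound} use the inverse to bound the size of the filling.

Diagrams between positive words are known to have good embedding properties (compare \cite[Section 3]{IN}). We need the following form of this fact.

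\begin{lemma}\label{lens}
Let $p$ and $q$ be nonempty parallel directed paths in $\cC$. Then the union $L(p,q)$ of $p$, $q$ and the closed 2-cells occurring in the filling of $p-q$ is contractible.
\end{lemma}

\begin{proof}
Call a finite contractible complex a {\it lens} if it has a folded map to $\cK$ and has exactly one source and one sink. By \eqref{euler}, every nonempty left link of a lens is connected.

Suppose that two nonempty parallel directed paths are homotopic in a subcomplex $A$ of $\cC$. Fold a van Kampen diagram for them over $A$. Then repeatedly delete a source or sink that is not an end of the paths, keeping the component that contains the paths. By Lemma \ref{collapse}(ii) we arrive at a lens mapping to $A$, in which both paths run from the source to the sink.

Next we show that a map from a lens $Z$ to $\cC$ is injective. As it is folded, it suffices to consider two vertices $a,b$ with the same image. Let $u$ and $v$ label directed paths from the source $s$ to $a$ and $b$, so that $u=v$ in $G$. If one of these words is empty then so is the other, and $a=b$. Otherwise take a lens $Z'$ in which $u$ and $v$ run from the source $s'$ to the sink $t'$. Let $Q$ be the component of $(s,s')$ in the fibre product $Z\times_{\cK}Z'$. Each left link of $Q$ is an intersection of two (possibly empty) subtrees of $LG(P)$, so it is empty or connected. By \eqref{euler}, the number of sinks of $Q$ equals $\chi(Q)$, which is at most $1$ by Lemma \ref{collapse}(i). Both $(a,t')$ and $(b,t')$ are sinks of $Q$. Hence $a=b$.

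We may now choose a lens $Z\subseteq\cC$, with as few 2-cells as possible, in which $p$ and $q$ run from source to sink. It contains the filling of $p-q$. Suppose that a 2-cell $\sigma$ of $Z$ does not occur in this filling. Removing the open cell $\sigma$ leaves a connected complex $A$ with $\chi(A)=0$, and $\pi_1(A)\cong\ZZ$ by Lemma \ref{collapse}(i). The loop $pq^{-1}$ is null-homologous in $A$, hence null-homotopic in $A$. This gives a lens inside $A$, contrary to minimality.

Finally, an edge of $Z$ lying on no 2-cell separates $Z$. The part containing its initial vertex contains the source, and the other part contains the sink, so the edge lies on $p$. Thus $Z=L(p,q)$.
\end{proof}

\begin{definition}
A {\it layered complex of type $(n,d)$} is a finite connected complex $Y$ with $b_1(Y)=0$, together with a map $f\colon Y\to\cC$ and subcomplexes $Y^0\subseteq\dots\subseteq Y^d=Y$, such that:
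\begin{enumerate}
\item[(i)] $Y^0$ is a connected graph with at most $n$ edges, and $Y^{j+1}$ is the union of $Y^j$ and some closed 2-cells;
\item[(ii)] every 2-cell $\tau$ of $Y^{j+1}$ occurs in an integral 2-chain $c$ of $Y$ such that $\partial c$ lies in $Y^j$ and $f$ is injective on the set of 2-cells occurring in $c$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{layers}
If a word $w$ of length $n\ge1$ is trivial in $G$, then it labels a closed path in a layered complex $Y$ of type $(n,n^2+2)$ with $|Y|\le|f(Y)|+|f(Y)|^2$.
\end{lemma}

\begin{proof}
Let $C^0\subseteq\cC$ be the image of a closed path labeled $w$. It has at most $n$ vertices and $n$ edges. Obtain $C^{j+1}$ from $C^j$ by adding all closed 2-cells that occur in fillings of 1-cycles of $C^j$. Each $C^j$ is finite, since it is enough to fill a basis of cycles.

Every source $v$ of $C^{j+1}$ lies in $C^j$. Otherwise $v$ lies on a 2-cell of a filling $c$ whose boundary involves no edge at $v$. The cells of $c$ at $v$, with their coefficients, then form a nonzero 1-cycle in the left link of $v$, which is impossible. By induction and duality, all sources and sinks of every $C^j$ lie in $C^0$. As there are no directed cycles, each vertex of $C^j$ lies on a directed path in $C^j$ with both ends in $C^0$.

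Consider the set of ordered pairs of vertices of $C^0$ that are joined by a directed path in $C^j$. It increases with $j$, so we can fix $j\le n^2$ for which it is the same for $C^j$ and $C^{j+1}$.

We claim that $H_1(C^{j+1};\QQ)$ is spanned by the cycles $p-q$, where $p$ and $q$ are parallel directed paths. Let $\eta$ be a rational 1-cocycle that vanishes on these cycles. Cycles of $C^j$ bound in $C^{j+1}$, so after subtracting a coboundary we may assume that $\eta=0$ on $C^j$. By the choice of $j$, $\eta$ then vanishes on every directed path in $C^{j+1}$ with both ends in $C^0$. Given a vertex $v$, choose a directed path $p$ from $C^0$ to $v$ and a directed path $q$ from $v$ to $C^0$. The number $\eta(p)=-\eta(q)$ depends only on $v$, and $\eta$ is the coboundary of this function. This proves the claim.

Choose a basis of $H_1(C^{j+1};\QQ)$ consisting of such cycles $p-q$. For each of them, glue a new copy of $L(p,q)$ to $C^{j+1}$ along the connected graph $p\cup q$. The resulting complex $Y$ maps to $\cC$, and $b_1(Y)=0$ by Lemma \ref{lens} and the Mayer--Vietoris sequence. Put $Y^i=C^i$ for $i\le j+1$ and $Y^i=Y$ for larger $i$. For a 2-cell in a copy of $L(p,q)$, the filling of $p-q$ in that copy satisfies condition (ii). There are at most $|f(Y)|$ copies, each with at most $|f(Y)|$ cells.
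\end{proof}

To invert the Fox matrix we first order the vertices of $\cC$ so that all edges point upwards. The signed count of turns used below follows Dicks and \v{S}uni\'c \cite{DS}; Zhao \cite{ZH} has a related construction for leaf spaces of foliations. We choose the signs at random, so that no invariant choice is required.

\begin{lemma}\label{order}
There is a random linear order $\prec$ on $G$ whose law is invariant under left multiplication and which satisfies $g\prec gx$ for all $g\in G$, $x\in X$.
\end{lemma}

\begin{proof}
\textit{Step 1: a partial order.} Give each edge of $\cC$ length $1$. In each 2-cell, and for each $0<\lambda<1$, draw a {\it chord} between the points at fraction $\lambda$ of the way along the two sides. A {\it rising path} is a finite concatenation of chords, traversed in either direction, and of nondegenerate segments of edges, traversed forwards.

A closed rising path contains no segment of an edge. Indeed, suppose that one does. Subdivide the edges at the ends of its pieces, and shorten it to a simple closed rising path that still contains an edge. Insert its chords as new edges, oriented along the path. Inserting a chord $z$ in a cell with sides $p_1p_2$ and $q_1q_2$ produces cells with sides $p_1z,q_1$ and $p_2,zq_2$. This only adds a pendant edge to one left link and to one right link. We obtain a simply connected Adian complex with a directed cycle, contrary to Lemma \ref{indicable}.

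Write $g\le h$ if there is a rising path from $g$ to $h$, and let $\Lambda$ be the poset obtained from this preorder on $G$. The group $G$ acts on $\Lambda$, and $g<gx$ in $\Lambda$ for every $x\in X$.

\textit{Step 2: $\Lambda$ is tree-like.} Say that an oriented tree $T$ {\it realizes} a finite set $F\subseteq\Lambda$ if $F$ is a set of vertices of $T$, the inclusion $F\to\Lambda$ extends to a map on all vertices that increases strictly along edges, and $T$ contains a directed path from $a$ to $b$ whenever $a<b$ in $F$. We claim that every finite $F$ is realized.

Choose representatives of $F$ in $G$, and a finite connected subcomplex $A_0\subseteq\cC$ containing them and rising paths for all relations between them. Choose a finite connected subcomplex $A\supseteq A_0$ in which all loops of $A_0$ are null-homotopic. By Step 1, at most one point of each edge is joined to a given vertex by a chain of chords. We can therefore subdivide the edges of $A$ at all points joined to vertices by chains of chords of $A$. The chords now match the two sides of each 2-cell edge by edge, affinely.

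Identify matched edges to obtain an oriented graph $T'$. Its vertices determine elements of $\Lambda$, which increase strictly along edges. The boundaries of 2-cells become null-homotopic in $T'$, so the 1-skeleton of $A_0$ lifts to the universal cover $T$ of $T'$. The two sides of a 2-cell of $A_0$ have the same lift, and so rising paths in $A_0$ become directed paths. Thus $T$ realizes $F$.

Two properties of $\Lambda$ follow. First, every interval $[x,a]$ is a chain, because in a tree there is only one arc from $x$ to $a$. Second, if $x,x'\le a,b$, then $x,x'\le z\le a,b$ for some $z$: take the lowest point of the arc from $a$ to $b$ in a tree realizing the four elements.

\textit{Step 3: signs.} Put $\eps(a,b)=1$ and $\eps(b,a)=-1$ when $a<b$. Now let $a,b$ be incomparable with a common lower bound $x$. By Step 2, the set $[x,a]\setminus[x,b]$ does not depend on $x$. Let $B(a,b)$ be its upward closure. Note that $a$ lies in $B(a,b)$ but not in $B(b,a)$. Give the countably many sets of this form independent labels, uniform in $[0,1]$. Put $\eps(a,b)=1$ if $B(a,b)$ has a smaller label than $B(b,a)$, and $\eps(a,b)=-1$ otherwise. Almost surely $\eps$ is antisymmetric and the following hold.
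\begin{enumerate}
\item[(S1)] If $a,b$ are as above and $a\le a'$, then $a',b$ are incomparable and $\eps(a',b)=\eps(a,b)$.
\item[(S2)] If $a,b,c$ are pairwise incomparable with a common lower bound $x$, then $\eps(a,b)+\eps(b,c)+\eps(c,a)=\pm1$.
\end{enumerate}
For (S1), the chain $[x,a']$ is $[x,a]\cup[a,a']$, so $B(a',b)=B(a,b)$ and $B(b,a')=B(b,a)$. For (S2), suppose first that some $y\ge x$ lies below exactly two of the elements, say $a$ and $b$. Then $\eps(a,c)=\eps(y,c)=\eps(b,c)$ by (S1). If there is no such $y$, then $B(a,b)=B(a,c)$, and likewise for $b$ and $c$, so the signs come from comparing three distinct numbers.

Define $\eps$ dually, with new independent labels, on incomparable pairs with a common upper bound. No incomparable pair has bounds of both kinds, since intervals are chains. The duals of (S1) and (S2) hold, and we use the same names for them. The law of $\eps$ is $G$-invariant.

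\textit{Step 4: an index.} A {\it fence} is a sequence $x_0,\dots,x_k$ of distinct elements of $\Lambda$, with $k\ge1$, in which $x_i$ and $x_j$ are comparable exactly when $|i-j|\le1$. Any two distinct elements are joined by a fence, for instance by a shortest path in the comparability graph. Set
\begin{equation}\label{index}
I(x_0,x_k)=\sum_{i=1}^{k}\eps(x_{i-1},x_i)+\sum_{i=1}^{k-1}\eps(x_{i-1},x_{i+1}).
\end{equation}

We check that this does not depend on the fence. Let $T$ realize a set containing the fence, and let $A_i$ be the monotone arc of $T$ between $x_{i-1}$ and $x_i$. If $A_i$ met $A_j$ with $j\ge i+2$, the bottom of each arc would lie below the top of the other, giving more comparabilities than a fence allows. The arcs $A_i$ and $A_{i+1}$ meet in a segment from $x_i$ to a vertex $y_i$, and this segment contains neither $x_{i-1}$ nor $x_{i+1}$. Hence the arc from $y_0=x_0$ to $y_k=x_k$ changes direction exactly at $y_1,\dots,y_{k-1}$. Denoting vertices of $T$ and their images in $\Lambda$ by the same letters, we have $\eps(y_{i-1},y_i)=\eps(x_{i-1},x_i)$.

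Moreover $y_{i-1}$ and $y_{i+1}$ are incomparable in $\Lambda$. For example, if $x_i$ is a local minimum and $y_{i-1}\le y_{i+1}$, then $x_{i-2}\le x_{i+1}$ (or $x_0\le x_2$ if $i=1$), which is forbidden. The other cases are symmetric. Now (S1) gives $\eps(y_{i-1},y_{i+1})=\eps(x_{i-1},x_{i+1})$. So \eqref{index} can be computed from the ends and turning points of the arc of $T$ from $x_0$ to $x_k$. Since any two fences are realized in one tree, $I$ is well defined. It is antisymmetric and takes odd values.

\textit{Step 5: transitivity.} We claim that distinct $g,h,k\in\Lambda$ satisfy
\begin{equation}\label{triangle}
I(g,h)+I(h,k)+I(k,g)=\pm1.
\end{equation}
Realize three fences joining them in one tree, and compute the three indices from the arcs of the tripod spanned by $g,h,k$. Let $m$ be its center. On the nondegenerate legs let $a,b,c$ be the first turning points or ends after $m$, and let $a',b',c'$ be the next ones, when they exist.

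Each leg is traversed once in each direction, so all terms coming from points beyond $a,b,c$ cancel. The two terms for a turn at $a$ also cancel. Indeed, each of them compares $a'$ with $m$, or with a point reached by continuing monotonically from $a$ through $m$, and by (S1) the choice of this point does not affect the sign. The same is true at $b$ and $c$, unless the path through $m$ continues monotonically into both other legs. Up to symmetry, what remains is as follows.
\begin{enumerate}
\item[(a)] Three legs leave $m$ upwards. The sum is $\eps(a,b)+\eps(b,c)+\eps(c,a)$.
\item[(b)] The legs of $a$ and $b$ leave $m$ upwards and that of $c$ downwards. The monotone segments meeting $m$ contribute $-1+1-1+1=0$. The sum is $\eps(a,b)+\eps(b,c')+\eps(c',a)$, or just $\eps(a,b)$ if $c$ is an end.
\item[(c)] There are two legs, both upwards. The sum is $\pm\eps(a,b)$.
\item[(d)] There are two legs, one upwards and one downwards. Only the monotone segments contribute, and the sum is $\pm(1+1-1)$.
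\end{enumerate}
With (S2), this proves \eqref{triangle}.

By \eqref{triangle}, the relation $I(g,h)>0$ is a linear order on $\Lambda$, and it extends $<$. Pull it back to $G$, breaking ties by further independent uniform labels on the elements of $G$.
\end{proof}

Let $J$ be the {\it Fox matrix} of $P$, that is, the $R\times X$ matrix over $\ZZ G$ of the boundary map $\partial\colon C_2(\cC)\to C_1(\cC)$ acting on row vectors. The next proof uses the classical wandering subspace argument; compare Linnell's work \cite{LI} on $\ell^2$ zero divisors in orderable groups.

\begin{lemma}\label{fox}
The matrix $J$ has a right inverse over $D$.
\end{lemma}

\begin{proof}
Let $V\subseteq\ell^2(G)^X$ be the closed span of the boundaries of the 2-cells of $\cC$, and let $\prec$ be the order of Lemma \ref{order}. For $g\in G$ let $V_{\succ g}$ and $V_{\succeq g}$ be the closed spans of the $\partial\sigma$ with $o(\sigma)\succ g$ and $o(\sigma)\succeq g$ respectively. Let $U_g$ be the orthogonal complement of $V_{\succ g}$ in $V_{\succeq g}$. The spaces $U_g$ are pairwise orthogonal.

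Vectors in $V_{\succ g}$ vanish on the edges leaving $g$. On those edges, the boundaries of the $|R|$ cells with $o(\sigma)=g$ restrict to the rows of the incidence matrix of the forest $LG(P)$. These rows are linearly independent, so $\dim U_g=|R|$.

Let $e_x$ be the edge from $1$ to $x$, and write $\Pi$ for orthogonal projection. The projections $\Pi_{U_g}$ depend measurably on $\prec$, as they are strong limits of operators determined by finitely many comparisons. By invariance of the law of $\prec$, the von Neumann dimension of $V$ satisfies
\begin{align*}
\dim_GV=\sum_{x\in X}\|\Pi_Ve_x\|^2
&\ge\mathbb E\sum_{x,g}\|\Pi_{U_g}e_x\|^2\\
&=\mathbb E\sum_{x,g}\|\Pi_{U_1}(g^{-1}e_x)\|^2=|R|.
\end{align*}
By additivity of dimension, $J$ is injective on $\ell^2(G)^R$. A nonzero row $\xi$ over $D$ with $\xi J=0$ would give, after clearing denominators on the left, such a row over $\mathcal N(G)\subseteq\ell^2(G)$. Hence the rows of $J$ are left linearly independent over $D$.
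\end{proof}

We now introduce the formulas that will describe this inverse. Below, ``bounded in terms of'' always means bounded by a {\it computable} function of the listed quantities. The objects being bounded need not be computable; in particular, the algorithm will never calculate in $D$.

\begin{definition}
Let $W$ be a complex over $P$ and let $a,b$ be vertices. We define factors, terms and sums of type $(a,b)$ over $W$, and their values in $D$, by simultaneous recursion.
\begin{enumerate}
\item[(i)] A {\it factor} of type $(a,b)$ is an edge from $a$ to $b$, or a symbol $(s)^{-1}$, where $s$ is a sum of type $(b,a)$ with nonzero value.
\item[(ii)] A {\it term} of type $(a,b)$ is a formal product of $k\ge0$ factors, of types $(a_0,a_1),\dots,(a_{k-1},a_k)$, where $a_0=a$ and $a_k=b$.
\item[(iii)] A {\it sum} of type $(a,b)$ is a formal sum $\pm m_1\pm\dots\pm m_k$ of $k\ge0$ terms of that type.
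\end{enumerate}
The {\it value} $\bar s$ is obtained by replacing each edge by its label and calculating in $D$. The {\it length} $|s|$ is the total number of symbols. The {\it complexity} is the ordinal below $\varepsilon_0$ given by $\kappa(e)=0$ for an edge, $\kappa((s)^{-1})=\omega^{\kappa(s)}$, and
\[
\kappa(y_1\cdots y_k)=\bigoplus_i\kappa(y_i),\qquad
\kappa(\pm m_1\pm\dots\pm m_k)=\bigoplus_i\omega^{\kappa(m_i)}
\]
for terms and sums respectively. Here $\oplus$ is the natural (Hessenberg) sum.
\end{definition}

The natural sum is strictly increasing in each argument, and a finite natural sum of ordinals below $\omega^\alpha$ is below $\omega^\alpha$. Products of sums are always multiplied out, and terms are never cancelled.

Values can be twisted by a function $v$ from the edges of $W$ to $\ZZ^r$. Let $D[[z_1,\dots,z_r]]$ be the ring of power series in central variables, and put $t_i=1+z_i$. This ring is a domain containing the Laurent polynomial ring $D[t_1^{\pm1},\dots,t_r^{\pm1}]$, and every series with nonzero constant term is a unit. Define $s^v$ by replacing each edge $e$ by $\bar e\,t^{v(e)}$, in multi-index notation. By induction $s^v$ is well defined and has constant term $\bar s$. A homomorphism $\theta\colon\ZZ^r\to\ZZ$ induces a homomorphism of power series rings that sends $t^a$ to $t^{\theta(a)}$ and $s^v$ to $s^{\theta v}$. We write $\|v\|$ for the largest absolute value of a coordinate of a value of $v$.

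\begin{lemma}\label{fractions}
There are Laurent polynomials $\alpha$ and $\beta\ne0$ with $s^v\beta=\alpha$ whose exponents are bounded in terms of $r$, $\|v\|$ and $|s|$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta\ne0$ have exponents in $[-m,m]^r$, and choose $k$ with $2(2k+1)^r>(2k+2m+1)^r$. Counting dimensions over $D$ gives a nonzero solution of $\alpha\beta'=\beta\alpha'$ with exponents in $[-k,k]^r$. Necessarily $\beta'\ne0$.

Now argue by induction. Suppose that $x_1\beta_1=\alpha_1$ and $x_2\beta_2=\alpha_2$. A solution of $\beta_1\beta'=\beta_2\alpha'$ gives $(x_1\pm x_2)\beta_1\beta'=\alpha_1\beta'\pm\alpha_2\alpha'$. A solution of $\alpha_2\beta'=\beta_1\alpha'$ gives $x_1x_2\beta_2\beta'=\alpha_1\alpha'$. If $x_1$ is a unit, then $\alpha_1\ne0$ and $x_1^{-1}\alpha_1=\beta_1$.
\end{proof}

In particular, for an integer-valued function $\varphi$ the element $s^\varphi$ lies in the division ring of fractions $D(t)$ of $D[t]$, which we also regard as a subring of $D((t))$. If $s^\varphi\neq0$, then its order at $t=0$ and its degree are bounded in absolute value in terms of $\|\varphi\|$ and $|s|$.

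We have no bound for the homomorphisms to $\ZZ$ provided by local indicability. The next lemma replaces such a homomorphism by a small function that respects finitely many given identities. This function need not come from a homomorphism defined on a subgroup of $G$.

\begin{lemma}\label{small}
Let $W$ be a finite connected complex over $P$ such that $\pi_1(W)\to G$ is nontrivial. Let $s_1,\dots,s_k$ be sums over $W$ with value $0$. Then there is an integer-valued function $\varphi$ on the edges of $W$ such that $\varphi$ is not a coboundary, $s_i^\varphi=0$ for all $i$, and $\|\varphi\|$ is bounded in terms of $|W|$ and $\max|s_i|$.
\end{lemma}

\begin{proof}
We first ignore the bound. Fix a base vertex, let $H\le G$ be the image of $\pi_1(W)$, and choose an epimorphism $\rho\colon H\to\ZZ$. Let $N$ be its kernel and let $\rho(h)=1$. By Proposition \ref{hughes}(ii), the subring $\bigoplus_iD_Nh^i$ is a skew Laurent polynomial ring. It is therefore an Ore domain, with division ring of fractions $D_H$. The injective homomorphism $\sum d_ih^i\mapsto\sum d_ih^it^i$ extends to a homomorphism $\iota\colon D_H\to D(t)$.

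For each vertex $a$, let $g_a\in G$ be the label of a chosen path from the base vertex to $a$. For an edge $e$ from $a$ to $b$ put $\psi(e)=\rho(g_a\bar eg_b^{-1})$. This function is nonzero on some closed path, so it is not a coboundary. By induction, every sum $s$ of type $(a,b)$ satisfies
\[
g_a\bar sg_b^{-1}\in D_H\quad\text{and}\quad\iota(g_a\bar sg_b^{-1})=g_as^\psi g_b^{-1}.
\]
Hence $s_i^\psi=0$ for all $i$.

Write $\psi=\theta v$, where $v$ takes values in $\ZZ^r$ and $\theta\colon\ZZ^r\to\ZZ$ is a homomorphism. To start, let $v$ send the edges bijectively to the standard basis. Lemma \ref{fractions} gives a bound $m$ and equations $s_i^v\beta_i=\alpha_i$ with exponents in $[-m,m]^r$. If $\theta$ is not injective on this box, it kills a primitive vector in $[-2m,2m]^r$. Compute a surjection $\ZZ^r\to\ZZ^{r-1}$ whose kernel is generated by that vector, compose $v$ with it, and repeat.

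Since $r$ decreases, we reach a factorization $\psi=\theta v$ for which $\theta$ is injective on the corresponding box, and $\|v\|$ is bounded in terms of $|W|$ and $\max|s_i|$. Applying $\theta$ to $s_i^v\beta_i=\alpha_i$ shows that $\alpha_i$ maps to $0$. By injectivity $\alpha_i=0$, so $s_i^v=0$. Thus $s_i^\varphi=0$ for every coordinate $\varphi$ of $v$. As $\psi$ is an integer combination of these coordinates, one of them is not a coboundary.
\end{proof}

An integral 1-cocycle $\varphi$ on $W$ defines a cover $\widehat W$ with cells $(\sigma,i)$, where $\sigma$ is a cell of $W$ and $i\in\ZZ$ is the {\it height} of the initial vertex. Thus an edge $e$ from $a$ to $b$ has lifts $(e,i)$ from $(a,i)$ to $(b,i+\varphi(e))$. Expressions over $\widehat W$ can be translated in height without changing their value, length or complexity. In products we translate the factors so that their types match.

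The following lemma adapts the expansion of rational expressions in \cite{DHS} to our setting.

\begin{lemma}\label{expand}
Let $\varphi$ be an integral 1-cocycle on a finite complex $W$ over $P$. To each term or sum $s$ of type $(a,b)$ one can assign sums $s_i$ of type $((a,0),(b,i))$ over $\widehat W$, for $i\in\ZZ$, such that:
\begin{enumerate}
\item[(i)] $s^\varphi=\sum_i\bar s_it^i$ in $D((t))$.
\item[(ii)] $s_i$ is empty for $i<-k$, where $k$ is bounded in terms of $|s|$ and $\|\varphi\|$; and $|s_i|$ is bounded in terms of $|s|$, $\|\varphi\|$ and $|i|$.
\item[(iii)] If $s$ is a sum, then $s_i$ is the signed sum of the $m_i$ over the terms $m$ of $s$.
\item[(iv)] Each term $m$ either {\rm lifts} or {\rm splits}. In the first case exactly one $m_i$ is nonempty, and it consists of a copy of $m$ in which each occurrence of an edge is replaced by a lift of that edge. In the second case all terms of all the $m_i$ have complexity less than $\kappa(m)$.
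\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the construction of expressions. Edges and empty products lift. For a sum use (iii) as the definition. For a product use the Cauchy product of the series, whose coefficients are finite sums by (ii). If all factors lift, then the product lifts. Otherwise it splits, since $\oplus$ is strictly increasing.

It remains to treat a factor $(s)^{-1}$. If all terms of $s$ lift with the same index $j$, then $s_j$ is a copy of $s$, and a translate of $(s_j)^{-1}$ is a lift of $(s)^{-1}$ with index $-j$.

Suppose that this is not the case, and fix $i$. Each term $m$ of $s$ contributes at most $\omega^{\kappa(m)}$ to $\kappa(s_i)$, with equality only if $m$ lifts with index $i$. Hence $\kappa(s_i)<\kappa(s)$ for every $i$. Since $\bar s\ne0$ we have $s^\varphi\ne0$. Let $j$ be least with $\bar s_j\ne0$; by Lemma \ref{fractions}, $|j|$ is bounded in terms of $|s|$ and $\|\varphi\|$. Define the coefficients of $(s)^{-1}$ by multiplying out
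\[
\sum_{k\ge0}(-1)^k\Bigl(\sum_{i>j}(s_j)^{-1}s_i\,t^{i-j}\Bigr)^k(s_j)^{-1}t^{-j}.
\]
This gives (i) and (ii). Every factor of a resulting term is either $(s_j)^{-1}$, of complexity $\omega^{\kappa(s_j)}$, or a factor of a term of some $s_i$, of complexity at most $\kappa(s_i)$. All these ordinals are below $\omega^{\kappa(s)}$, and so is any finite natural sum of them. Thus $(s)^{-1}$ splits.
\end{proof}

\begin{lemma}\label{bound}
If $Y$ is a layered complex of type $(n,d)$, then $|f(Y)|$ is bounded in terms of $P$, $n$ and $d$.
\end{lemma}

\begin{proof}
For a 2-cell $\sigma$ with sides $p,q$ and an edge $e$ of a complex $W$ over $P$, let
\[
J_W(\sigma,e)=\sum_{p=p'ep''}p'-\sum_{q=q'eq''}q',
\]
a sum of type $(o(\sigma),o(e))$. For $W=\cK$ the value of this matrix is $J$.

A {\it stage} consists of a finite connected complex $W$ over $P$, a map $\pi\colon Y\to W$, and sums $K(e,\sigma)$ of type $(o(e),o(\sigma))$ over $W$, indexed by the edges $e$ and 2-cells $\sigma$ of $\pi(Y)$. We require that
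\begin{enumerate}
\item[(a)] $W$ is the union of $\pi(Y)$ and the edges occurring in $K$;
\item[(b)] $\bar J_W\bar K$ is the identity matrix.
\end{enumerate}
In (b) we omit the columns of $J_W$ for edges outside $\pi(Y)$, which are empty. The {\it size} of a stage is $|W|$ plus the total length of the entries of $K$.

There is a first stage with $W\subseteq\cK$ whose size is bounded in terms of $P$. Indeed, by Lemma \ref{fox}, Gaussian elimination expresses a right inverse of $J$ by sums over $\cK$, whose lengths are bounded whichever pivots are used. Keep the entries indexed by cells in the image of $Y$.

Call a stage {\it final} if $\pi_1(W)\to G$ is trivial. In that case $W\to\cK$ lifts to a map $W\to\cC$ whose composite with $\pi$ is $f$, so $|f(Y)|\le|W|$. It therefore suffices to reach a final stage of bounded size.

\textit{Step 1: $K$ detects the cells of $Y$.} Let $\varphi$ be an integral cocycle on $W$ such that $J_W^\varphi K^\varphi$ is the identity; for example, $\varphi=0$. Since $b_1(Y)=0$, the map $\pi$ lifts to $\pi'\colon Y\to\widehat W$. Let $h(y)$ be the height of $\pi'(y)$, normalized to vanish at a vertex of $Y^0$. To a 1-chain or 2-chain $c=\sum c_\tau\tau$ of $Y$ associate the row of Laurent polynomials
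\[
\hat c(\sigma)=\sum_{\pi(\tau)=\sigma}c_\tau\,f(o(\tau))\,t^{h(o(\tau))}.
\]
For a 2-chain, the definition of $J_W$ gives $\widehat{\partial c}=\hat c\,J_W^\varphi$, and hence
\begin{equation}\label{solve}
\hat c=\widehat{\partial c}\,K^\varphi.
\end{equation}

Let $\tau$ be a 2-cell of $Y^{j+1}$, and take $c$ as in the definition of a layered complex. Distinct cells of $c$ with the same image under $\pi$ correspond to the same relation and have different images in $\cC$. Their initial vertices therefore give different elements of $G$, and no cancellation occurs in $\hat c$. So the coefficient of $t^{h(o(\tau))}$ in $\hat c(\pi(\tau))$ is nonzero. We draw two conclusions from \eqref{solve}.

First, $K(e,\pi(\tau))$ is nonempty for some edge $e$ of $\pi(Y^j)$. Let $e_j$ be the number of edges of $\pi(Y^j)$, and let $k_j$ be the total number of terms in the rows of $K$ indexed by these edges. Then $\pi(Y^{j+1})$ has at most $k_j$ 2-cells, so
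\begin{equation}\label{edges}
e_0\le n,\qquad e_{j+1}\le e_j+\ell k_j.
\end{equation}

Second, let $B$ bound the absolute values of the orders and degrees of the nonzero entries of $K^\varphi$. If $|h|\le M$ on $Y^j$, then the exponents in $\hat c$ lie in $[-M-B,M+B]$. Hence $|h|\le M+B+\ell\|\varphi\|$ on $Y^{j+1}$. It follows that
\begin{equation}\label{height}
|h|\le n\|\varphi\|+d(B+\ell\|\varphi\|)\quad\text{on }Y.
\end{equation}

\textit{Step 2: the next stage.} Suppose that the stage is not final. Apply Lemma \ref{small} to the entries of $J_WK-1$ and to the sums $p-q$, where $p,q$ are the sides of a 2-cell of $W$. The equations $(p-q)^\varphi=0$ say that the resulting function $\varphi$ is a cocycle. It is not a coboundary, and $J_W^\varphi K^\varphi$ is the identity, so Step 1 applies.

For cells $(e,i)$ and $(\sigma,k)$ of $\pi'(Y)$, let $K'((e,i),(\sigma,k))$ be the coefficient $K(e,\sigma)_{k-i}$ of Lemma \ref{expand}, translated by $i$. Let $W'\subseteq\widehat W$ be the union of $\pi'(Y)$ and the edges occurring in $K'$. It is connected, because the edges of a sum of type $(a,b)$ are connected to $a$ through edges of that sum.

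All edges of a 2-cell of $\pi'(Y)$ lie in $\pi'(Y)$. Hence the entry of $\bar J_{W'}\bar K'$ at $((\sigma,i),(\sigma',k))$ is the coefficient of $t^{k-i}$ in the $(\sigma,\sigma')$ entry of $J_W^\varphi K^\varphi$. So (b) holds, and $(W',\pi',K')$ is a stage. By \eqref{height} and Lemmas \ref{fractions}--\ref{expand}, its size is bounded in terms of $P$, $n$, $d$ and the size of the previous stage.

\textit{Step 3: a decreasing rank.} Let $\alpha_j$ be the natural sum of the complexities $\kappa(K(e,\sigma))$, over all $\sigma$ and all edges $e$ of $\pi(Y^j)$. It is a natural sum of $k_j$ powers of $\omega$, so it determines $k_j$. Let $\mu$ be the total number of occurrences of edges in $K$, and let $\nu$ be the number of vertices of $W$. Put
\[
\delta_0=n-e_0,\qquad\delta_{j+1}=e_j+\ell k_j-e_{j+1},\qquad\delta_*=e_d+\mu+1-\nu.
\]
These integers are nonnegative, by \eqref{edges} and because $W$ is connected with at most $e_d+\mu$ edges. The {\it rank} of the stage is the tuple of ordinals
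\[
(\delta_0,\alpha_0,\delta_1,\alpha_1,\dots,\delta_d,\alpha_d,\delta_*).
\]
We claim that Step 2 decreases the rank lexicographically. Primes will refer to the new stage.

Suppose that all entries before $\delta_j$ are unchanged. Then $e_i$ and $k_i$ are unchanged for $i<j$. Since $\pi'(Y^j)$ maps onto $\pi(Y^j)$, we have $e_j'\ge e_j$, and so $\delta_j'\le\delta_j$.

Suppose that also $\delta_j'=\delta_j$. Then each edge of $\pi(Y^j)$ has exactly one lift in $\pi'(Y^j)$. In passing from $\alpha_j$ to $\alpha_j'$, each term $m$ in the relevant rows is therefore replaced by the terms of finitely many of the $m_i$, with each index $i$ used at most once. By Lemma \ref{expand}(iv) we get $\alpha_j'\le\alpha_j$, with equality only if every such term is replaced by its lift.

Finally, suppose that all entries before $\delta_*$ are unchanged. Then $e_d'=e_d$ and every term of $K$ is replaced by its lift. Thus $\mu'=\mu$, and by (a) the map $W'\to W$ is onto. If it were injective on vertices, the heights in $W'$ would define a function on the vertices of $W$ with coboundary $\varphi$. This is excluded, so $\nu'>\nu$ and $\delta_*'<\delta_*$. The claim follows.

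\textit{Step 4: the number of stages.} From $P$, $n$ and $d$ we can compute numbers $N_0\le N_1\le\cdots$ such that stage $i$, if it is reached, has size at most $N_i$. There are finitely many shapes of expressions of bounded length, and the complexity of an expression depends only on its shape. So we can compute finite sets $\Omega_i$ of tuples of ordinals, in Cantor normal form, such that the rank of stage $i$ lies in $\Omega_i$.

The strictly decreasing sequences $r_0>\dots>r_k$ with $r_i\in\Omega_i$ form a finitely branching tree. It has no infinite branch, because the tuples are well ordered. By K\"onig's lemma it is finite. By examining $k=0,1,2,\dots$ in turn we can therefore compute a $k$ for which there is no such sequence. A final stage is reached before stage $k$, and so $|f(Y)|\le N_k$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Let $w$ have length $n\ge1$. Compute the bound $N$ of Lemma \ref{bound} for layered complexes of type $(n,n^2+2)$. List the finitely many connected complexes over $P$ with at most $N+N^2$ cells. Accept $w$ if one of them has $b_1=0$ and contains a closed path labeled $w$, and reject it otherwise.

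If $w=1$ in $G$, then $w$ is accepted, by Lemmas \ref{layers} and \ref{bound}. Conversely, suppose that $w$ labels a closed path in a finite connected complex $Y$ over $P$ with $b_1(Y)=0$. The image of $\pi_1(Y)$ in $G$ is finitely generated and does not map onto $\ZZ$. It is trivial by Lemma \ref{indicable}, so $w=1$ in $G$.

By Adian's embedding theorem \cite{AD}, words $u,v\in X^+$ are equal in $Sgp\langle X\vert R\rangle$ exactly when $uv^{-1}=1$ in $G$. This gives the second statement. \hfill$\Box$

\bigskip

Two consequences follow quickly. The first concerns subgroup membership.

\begin{Prop}
Let $P=(X,R)$ be a finite Adian presentation. Suppose that the first letters of $a_1,\dots,a_k\in X^+$ lie in distinct components of $LG(P)$, and that their last letters lie in distinct components of $RG(P)$. Then membership in the subgroup $\langle a_1,\dots,a_k\rangle$ of $Gp\langle X\vert R\rangle$ is decidable. In particular, one can decide whether a word is a power of a given positive word.
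\end{Prop}

\begin{proof}
Adding a letter $y$ and the relations $ya_i=a_iy$ gives another Adian presentation. Its group is an HNN extension of $G$. By Britton's lemma, $g\in G$ lies in the subgroup exactly when $yg=gy$, and Theorem \ref{main} decides this.
\end{proof}

The second concerns the inverse semigroups studied in \cite{IMR}.

\begin{Cor}
Given a finite Adian presentation $(X,R)$ and a word $w$, one can decide whether $w$ is an idempotent of $Inv\langle X\vert R\rangle$. The same holds for the inverse monoid $Inv\langle X\vert uv^{-1}=1,\ (u,v)\in R\rangle$.
\end{Cor}

\begin{proof}
Both are $E$-unitary with maximal group image $G$ \cite{IMR}. In each of them, $w$ is therefore an idempotent exactly when $w=1$ in $G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} S. I. Adian, \emph{Defining relations and algorithmic problems for groups and semigroups}, Proc. Steklov Inst. Math. 85 (1966).

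\bibitem{DHS} W. Dicks, D. Herbera and J. S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra 32 (2004), 1127--1149.

\bibitem{DS} W. Dicks and Z. \v{S}uni\'c, \emph{Orders on trees and free products of left-ordered groups}, Canad. Math. Bull. 63 (2020), 335--347.

\bibitem{GE} S. M. Gersten, \emph{Reducible diagrams and equations over groups}, in: Essays in Group Theory, Springer, 1987, 15--73.

\bibitem{HO} J. Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. 324 (1981), 165--174.

\bibitem{HU} I. Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. 23 (1970), 181--188.

\bibitem{IN} M. Inam, \emph{The word problem for some classes of Adian inverse semigroups}, Semigroup Forum 95 (2017), 192--221.

\bibitem{IMR} M. Inam, J. Meakin and R. Ruyle, \emph{A structural property of Adian inverse semigroups}, Semigroup Forum 94 (2017); arXiv:1511.03720.

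\bibitem{JLi} A. Jaikin-Zapirain and M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, arXiv:2303.05976.

\bibitem{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. 376 (2020), 1741--1793.

\bibitem{LI} P. A. Linnell, \emph{Zero divisors and $L^2(G)$}, C. R. Acad. Sci. Paris S\'er. I Math. 315 (1992), 49--53.

\bibitem{LU} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{MG} W. Magnus, \emph{Das Identit\"atsproblem f\"ur Gruppen mit einer definierenden Relation}, Math. Ann. 106 (1932), 295--307.

\bibitem{ML} A. Malkhasyan, \emph{Solution of the word problem for semigroups without cycles}, arXiv:2007.09875.

\bibitem{NB} C.-F. Nyberg-Brodda, \emph{The word problem for one-relation monoids: a survey}, Semigroup Forum 103 (2021), 297--355.

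\bibitem{RM} J. H. Remmers, \emph{On the geometry of semigroup presentations}, Adv. Math. 36 (1980), 283--296.

\bibitem{S1} O. A. Sarkisyan, \emph{Some relations between the word and divisibility problems in groups and semigroups}, Math. USSR-Izv. 15 (1980), 161--171.

\bibitem{S2} O. A. Sarkisyan, \emph{On the word and divisibility problems in semigroups and groups without cycles}, Math. USSR-Izv. 19 (1982), 643--656.

\bibitem{WI} D. T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu 21 (2022), 659--674.

\bibitem{ZH} B. Zhao, \emph{Left orderability and taut foliations with orderable cataclysm}, arXiv:2210.04719.

\end{thebibliography}

\end{document}
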